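# Stable Many-to-Many Matchings with Large Quotas in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study two-sided markets in which a pair of agents may trade many units and all quantities are written in binary. Deferred acceptance can take exponentially many steps in such markets, and polynomial algorithms are known only for special preferences. We give a deterministic algorithm that finds a stable allocation for arbitrary substitutable and size-monotone choice functions in time $(m+\log U)^{O(\log m)}$, where $m$ is the number of acceptable pairs and $U$ is the largest quantity. With ties and lower quotas on both sides, we compute in quasi-polynomial time a critical relaxed-stable matching with the $\frac23$ size guarantee of Nasre, Nimbhorkar and Ranjan. When quantities are zero or one but salaries range over exponentially many values, our running time is polynomial.

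These results follow from a quasi-polynomial algorithm for finding a fixed point of any monotone $\ell_1$-nonexpansive map. It also decides the ARRIVAL problem in time $n^{O(\log n)}$.

## 1 Introduction

Many two-sided markets allocate quantities. A contractor divides hours among firms, a school reserves blocks of seats for districts, and a supplier commits volume to buyers. These agents have diminishing returns, are often indifferent between offers, and may have minimum requirements.

Stable outcomes are usually computed by deferred acceptance [GS62], whose running time grows with the number of units. The same is true of the algorithm of Nasre, Nimbhorkar and Ranjan [NNR23] for ties and lower quotas, which uses one level for each unit of lower quota. This is polynomial in their model, where a pair is matched at most once, but exponential once quantities are given in binary. We show how to avoid this dependence for the whole class of substitutable, size-monotone preferences.

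The input is a bipartite graph $G=(\mathcal A\cup\mathcal B,E)$ with $n$ vertices and $m$ edges. Edge $e$ carries $\mu_e\le U$ units. An *allocation* is an integer vector $0\le z\le\mu$. Each vertex $v$ has a *choice function* $C_v$, given by an oracle. It maps each integer vector $x$ of offers on the edges at $v$ to an integer vector $0\le C_v(x)\le x$.

**Definition 1 (Substitutes).** $C_v$ is *substitutable* if $y\le x$ implies $C_v(y)\ge\min(C_v(x),y)$. It is *size-monotone* if $y\le x$ implies $\|C_v(y)\|_1\le\|C_v(x)\|_1$.

**Definition 2 (Stable Allocation).** An allocation $z$ is *stable* if every vertex chooses all of its units in $z$, and there is no edge $e$ with $z_e<\mu_e$ on which both endpoints would accept an additional unit.

This is the model of Alkan and Gale [AG03]. It includes the choice functions induced by $M^\natural$-concave utilities [EFT03, MY15].

**Ties and lower quotas:** We also consider the model of [NNR23] with multiplicities. Each vertex has quotas $0\le q^-(v)\le q^+(v)$ in binary. Each endpoint of $e$ gives the $t$-th unit of $e$ an integer rank, where smaller is better. Ranks are nondecreasing in $t$, may be tied, and are computable in polynomial time.

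A *matching* $M$ is a set of units with $|M(v)|\le q^+(v)$ for all $v$. A vertex is *under-subscribed* if $|M(v)|<q^+(v)$, *deficient* if $|M(v)|<q^-(v)$, and *surplus* if $|M(v)|>q^-(v)$. A unit outside $M$ *blocks* if each endpoint is under-subscribed or strictly prefers it to a unit that it holds.

**Definition 3 (Critical Relaxed-Stable Matching [NNR23]).** $M$ is *critical* if it minimizes $\sum_v\max\{0,q^-(v)-|M(v)|\}$. A blocking unit is *justified at* its endpoint $v$ if $v$ is not under-subscribed and no strictly worse unit held by $v$ has a surplus other endpoint. $M$ is *relaxed-stable* if every blocking unit is justified at some endpoint.

**Our contribution:** All our algorithms are deterministic.

**Theorem 1.** *For substitutable, size-monotone choice functions, a stable allocation can be computed in time $(m+\log U)^{O(\log m)}$.*

**Theorem 2.** *With multiplicities, ties and two-sided lower quotas, a critical relaxed-stable matching $M$ can be computed in time $L^{O(\log n)}$, where $L$ is the input length. It satisfies $|M|\ge\frac23|M'|$ for every relaxed-stable matching $M'$.*

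Both theorems are consequences of the following result.

**Theorem 3.** *Let $f$ map an integer box of dimension $d\ge2$ and side lengths at most $R$ into itself. Suppose that $f$ is monotone, satisfies $\|f(x)-f(y)\|_1\le\|x-y\|_1$, and is given by an evaluation oracle.*

*(a) A fixed point of $f$ can be found in time $(d+\log R)^{O(\log d)}$.*

*(b) If $|f_j(x)-x_j|\le\Delta$ for all $x$ and $j$, one can be found in time polynomial in $d$, $\log R$ and $\Delta$.*

Part (b) gives a polynomial algorithm for job markets with exponentially many salary levels (Corollary 10). Part (a) gives a quasi-polynomial algorithm for ARRIVAL (Corollary 11).

**Challenges in our setting:** Think of $x$ as a vector of cutoffs and of $f(x)-x$ as excess demand. We want to perform a binary search on $x$, which raises three difficulties.

1. The center of the box usually has both positive and negative excess, so it does not show where the solution lies. We must remove one kind of excess while staying near the center.
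2. Excess can circulate for an exponentially long time. Recursion handles circulation that avoids a constant fraction of the coordinates. When circulation involves almost all coordinates, we show that one further recursive call shrinks the box.
3. Coordinates can also be coupled by bounded forces acting over long distances. We handle these by a calibration argument, which also proves part (b).

**Related work:** Stable allocations can be found in polynomial time for linear orders on partners [BB02, DM10] and for ordered polymatroids [IY20]. The algorithms for discrete concave utilities in [EFT03, FT07] are pseudo-polynomial.

The description of stable matchings as monotone fixed points comes from [Ada00, Fle03, HM05], and Feder [Fed92] used nonexpansive maps. Algorithms for general monotone maps take $(\log R)^{O(d)}$ steps [DQY11, CL22]. For $\ell_1$-contractions, polynomially many queries suffice, but that algorithm is not time-efficient [HLSW25]. ARRIVAL [DGK+17] reduces to this problem [Has25], and the best general bound for it known to us is $2^{O(\sqrt n\log n)}$ [GHH21]. We know of no earlier quasi-polynomial bound for Theorem 1 or Theorem 3(a).

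Section 3 uses deterministic calibration in the sense of Kakade and Foster [KF08], implemented with multiplicative weights [AHK12]. Our recursion on small sets is similar in spirit to the parity game algorithm of Parys [Par19]. The contracts in Section 5.2 follow the edge duplication method of Yokoi [Yok21] and Csáji [Csá24], which builds on Király's algorithm [Kir13]. The factor $\frac23$ is optimal under the Small Set Expansion Hypothesis [DMM22].

## 2 Preliminaries

We write $\|\cdot\|$ for the $\ell_1$ norm and $\vee$ for the coordinatewise maximum. For a box $K=[a,b]$, the map $\operatorname{clip}_K$ moves each coordinate to the nearest point of $[a_j,b_j]$. The *dimension* of $K$ counts the coordinates with $a_j<b_j$. For a vector $g$ and a set $Q$, put $g_Q=\sum_{j\in Q}g_j$.

### 2.1 Monotone nonexpansive maps

A map $f$ from a real box to $\mathbb R^d$ is *admissible* if it is monotone and $\|f(x)-f(y)\|\le(1-\gamma)\|x-y\|$ for some $\gamma\ge0$. It is a *contraction* if $\gamma>0$. Admissibility is preserved by restriction, by adding a constant, and by clipping. The *excess* of $f$ is $g(x)=f(x)-x$. We put

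$$P(x)=\sum_j g_j(x)^+,\qquad N(x)=\sum_j g_j(x)^-.$$

The reflection $x\mapsto-f(-x)$ exchanges $P$ with $N$ and upward with downward movement.

**Definition 4 ($\eta$-Solution).** A point $x\in K=[a,b]$ is an *$\eta$-solution of $g$ on $K$* if $g_j(x)\le\eta$ whenever $x_j<b_j$, and $g_j(x)\ge-\eta$ whenever $x_j>a_j$.

The $0$-solutions are the fixed points of $\operatorname{clip}_K\circ f$. For a contraction there is exactly one, and it depends monotonically and continuously on $a$ and $b$. If $f$ maps $K$ into itself, every $\eta$-solution has $|g_j|\le\eta$ for all $j$.

**Observation 1.** *Let $f$ be admissible.*

*(i) If $x\le y$ and $x_j=y_j$, then $g_j(x)\le g_j(y)$.*

*(ii) If $y\ge x$ on $Q$ and $y\le x$ outside $Q$, then $g_Q(y)\le g_Q(x)-\gamma\|(y-x)^+\|$. If the hypotheses hold only up to $\zeta$ in each coordinate, then $g_Q(y)\le g_Q(x)+2d\zeta$.*

*(iii) If $x\le y$, then $P(y)-P(x)\le N(y)-N(x)$.*

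*(iv) The point $y=\operatorname{clip}_K f(x)$ is a $\|y-x\|$-solution on $K$.*

*(v) If $\gamma>0$ and $g(x^*)=0$, then $\|(x^*-x)^+\|\le P(x)/\gamma$ and $\|(x-x^*)^+\|\le N(x)/\gamma$.*

*Proof.* Part (i) is monotonicity. For (ii), let $w=x\vee y$. By (i), $g_j(w)\ge g_j(y)$ on $Q$ and $g_j(w)\ge g_j(x)$ outside $Q$. Moreover,

$$\sum_j g_j(w)-\sum_j g_j(x)=\|f(w)-f(x)\|-\|w-x\|\le-\gamma\|w-x\|.$$

This gives the first statement. For the second, replace $y_j$ by $x_j$ wherever a hypothesis fails, and use that $g$ is $2$-Lipschitz.

Part (iii) is (ii) with $Q$ the set of all coordinates. For (iv), $y_j<b_j$ implies $f_j(x)\le y_j$, so $g_j(y)\le f_j(y)-f_j(x)\le\|y-x\|$. The other condition is symmetric. For (v), apply (ii) with $Q=\{j:x^*_j>x_j\}$, and then reflect. ∎

### 2.2 Reduction to contractions

Let $f$ be as in Theorem 3. Extend it to the real box by

$$\hat f(x)=\int_0^1 f(\lfloor x+\theta\mathbf 1\rfloor)\,d\theta .$$

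One value of $\hat f$ needs at most $d+1$ values of $f$. The rounded point has mean $x$, and the rounded versions of $x$ and $y$ have mean distance $\|x-y\|$. Hence $\hat f$ is admissible, maps the box into itself, and inherits the bound $\Delta$.

**Lemma 4.** *From a point $y$ with $\|\hat f(y)-y\|<1$, a fixed point of $f$ can be computed in polynomial time.*

*Proof.* Let $K=[\lfloor y\rfloor,\lceil y\rceil]$. Iterating $\operatorname{clip}_K\circ f$ from the lower corner reaches an integer $0$-solution $z$ on $K$ within $d$ steps.

Let $Q=\{j:g_j(z)>0\text{ or }z_j>y_j\}$. On $Q$ we have $z_j\ge y_j$ and $g_j(z)\ge0$. Observation 1(ii) gives $P(z)=g_Q(z)\le g_Q(y)<1$. Since $P(z)$ is an integer, it is zero. By reflection, $N(z)=0$. ∎

For an admissible $f$ on $B=[\ell,h]$, the *damped map*

$$f^\circ(x)=\ell+(1-\gamma)\bigl(\operatorname{clip}_B f(x)-\ell\bigr)$$

is a contraction of $B$ into itself. Suppose that $\gamma\|h-\ell\|\le\eta/2$ and that $x$ is within $\eta/4$ of its fixed point. Then $\|\operatorname{clip}_Bf(x)-x\|\le\eta$, so Observation 1(iv) yields an $\eta$-solution for $f$.

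## 3 Bounded excess can be cleared in polynomial time

We prove a statement more general than Theorem 3(b), because Section 4 needs it. There, the excess itself is unbounded, but we can compute a bounded substitute for it.

Let $f$ be a contraction on $K=[a^0,b^0]$, whose sides are at most $R\ge1$. Fix a set $I$ of coordinates and numbers $0<\beta\le\Phi$. Let $\Omega\le\infty$ be such that every $\beta$-solution $z$ on $K$ has $g_i(z)<\Omega$ for all $i\in I$. Choose $0<\xi<1/2$ with

$$100\,d\nu\xi\le\gamma\beta,\qquad\text{where }\nu=d\lceil4\ln(R/\xi)\rceil. \tag{1}$$

Call $z\in K$ *tame* if $g_i(z)\le\Omega$ for all $i\in I$, and $z$ satisfies the conditions of a $0$-solution on $K$ in every coordinate outside $I$.

**Definition 5 (Probe).** Let $\tau\in\prod_{i\in I}[a^0_i,b^0_i]$. A *probe at $\tau$* is a vector $v\in\mathbb R^I$ with two properties. First, $|v_i|\le\Phi$ whenever $a^0_i<b^0_i$. Second, if $z$ is tame, $Q\subseteq I$, $z\ge\tau-2\xi$ on $Q$, and $z\le\tau+2\xi$ on $I\setminus Q$, then

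$$g_Q(z)\le v_Q+5d\xi,\qquad g_{I\setminus Q}(z)\ge v_{I\setminus Q}-5d\xi. \tag{2}$$

**Lemma 5.** *A $\beta$-solution on $K$ can be computed with time and number of probes polynomial in $d$, $\Phi/\beta$ and $\log(R/\xi)$. In addition, the computation needs one $\xi$-solution on a sub-box in which the coordinates of $I$ are fixed.*

*Proof.* We shrink a box $[a,b]\subseteq K$, initially $K$, in the coordinates of $I$. Let $z$ be its $0$-solution, which the algorithm does not know. We keep

$$r(z)=\sum_{z_j<b^0_j}g_j(z)^++\sum_{z_j>a^0_j}g_j(z)^-$$

small. Initially $r(z)=0$. A round is performed as long as some $i_0\in I$ has $b_{i_0}-a_{i_0}>8\xi$.

**Choosing the probes.** For each $i\in I$ with $a_i<b_i$, take a grid in $[a_i,b_i]$ that contains both endpoints and has spacing at most $\xi$. For each grid point $s$, define

$$\varphi_s(t)=\operatorname{clip}_{[0,1]}\frac{s-t}{\xi},\qquad \psi_s(t)=\operatorname{clip}_{[0,1]}\frac{t-s}{\xi}.$$

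The *tests* of coordinate $i$ are the functions $\varphi_s$ and $-\psi_s$. Each starts with weight one. Put $\theta=\beta/(100d\nu\Phi)$, and let $T$ be the least odd integer above $\theta^{-2}\ln(2R/\xi+4)$. Repeat the following $T$ times.

The weighted average of the tests of $i$ is nonincreasing and $1/\xi$-Lipschitz. It is nonnegative at $a_i$ and nonpositive at $b_i$. By binary search, find $\tau_i$ at which its absolute value is at most $\theta$. If $a_i=b_i$, put $\tau_i=a_i$. Obtain a probe $v$ at $\tau$, and multiply the weight of each test $\chi$ of $i$ by $1+\theta v_i\chi(\tau_i)/\Phi$.

Grid points have equal weights if they lie between the same two earlier values of $\tau_i$ and are farther than $\xi$ from both. Thus the weights can be stored in $O(T)$ groups.

The total weight of coordinate $i$ grows by a factor of at most $1+\theta^2$ in each repetition. Since $\ln(1+\theta t)\ge\theta t-\theta^2$ for $|t|\le1$, every test satisfies

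$$\frac1T\sum_{t=1}^T v^t_i\,\chi(\tau^t_i)\le3\theta\Phi. \tag{3}$$

**Shrinking the box.** Let $\lambda$ be the median of the values $\tau^t_{i_0}$. Either lower $b_{i_0}$ to $\lambda+2\xi$ or raise $a_{i_0}$ to $\lambda-2\xi$, whichever leaves the shorter side. The side shrinks by a factor of at most $\frac34$, so there are at most $\nu$ rounds. We prove by induction that each round increases $r$ by at most $\beta/(2\nu)$.

Consider lowering $b_{i_0}$, and move it continuously to its new value. Let $z'\le z$ be the $0$-solution at some moment after the start, and put $w=g_{i_0}(z')^+$.

We first show that $r(z')\le r(z)+2w$. For $j\ne i_0$ we have $g_j(z')\le g_j(z)$. This follows from Observation 1(i) if $z'_j=z_j$, and from $g_j(z')\le0\le g_j(z)$ otherwise. In the same way, $g_{i_0}$ increases by at most $w$. The sum of all excesses does not decrease, so the decreases total at most $w$. The negative terms of $r$ therefore grow by at most $w$. If $j\ne i_0$ and $g_j(z')>0$, then $z'_j=z_j=b_j$, so its positive term does not grow. Coordinate $i_0$ adds at most $w$.

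Next suppose that $z'$ is tame and $w>0$. Then $z'_{i_0}\ge\lambda+2\xi$. For each coordinate with tests, let $s_i$ be the largest grid point not exceeding $z'_i$. For $\alpha\in[0,1)$, the set $Q=\{i:\varphi_{s_i}(\tau^t_i)>\alpha\}$ satisfies the hypotheses of (2). Integrating the first inequality of (2) over $\alpha$ gives

$$\sum_i\varphi_{s_i}(\tau^t_i)\,g_i(z')\le\sum_i\varphi_{s_i}(\tau^t_i)\,v^t_i+5d\xi .$$

Every term on the left is nonnegative, since a positive coefficient implies $z'_i>a_i$. The coefficient of $i_0$ is one whenever $\tau^t_{i_0}\le\lambda$, which holds for at least half of the repetitions. Averaging over $t$ and using (1) and (3), we obtain

$$w\le 6d\theta\Phi+10d\xi\le\beta/(4\nu).$$

Thus, whenever $z'$ is tame, $r(z')\le r(z)+\beta/(2\nu)\le\beta/2$. Then $z'$ is a $\beta$-solution on $K$, so $g_i(z')<\Omega$ holds *strictly* for all $i\in I$. The same is true at the start. The set of moments at which $z'$ is tame is therefore nonempty, closed and open, so it contains all moments.

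Raising $a_{i_0}$ is symmetric. It uses the tests $-\psi_s$ and the second inequality of (2).

**The output.** At the end, $r(z)\le\beta/2$ and all sides in $I$ are at most $8\xi$. Fix the coordinates of $I$ at $a$, and obtain a $\xi$-solution $y$ in the other coordinates. Then $\|\operatorname{clip}_{[a,b]}f(y)-y\|\le8d\xi$. By contraction, $\|y-z\|\le8d\xi/\gamma\le\beta/4$. Consequently,

$$\|\operatorname{clip}_Kf(y)-y\|\le r(z)+2\|y-z\|\le\beta,$$

and Observation 1(iv) gives the required point. ∎

*Proof of Theorem 3(b).* Damp $\hat f$ with $\gamma=1/(4dR)$. Apply Lemma 5 with all coordinates in $I$, and with $\beta=1/(4d)$, $\Phi=\Delta+1$ and $\Omega=\infty$. By Observation 1(ii), $g(\tau)$ is a probe at $\tau$. The resulting point satisfies the hypothesis of Lemma 4. ∎

## 4 Fixed points in quasi-polynomial time

### 4.1 Algorithm

#### 4.1.1 Algorithm overview

The procedure Solve computes an $\eta$-solution of an admissible map on a box with sides at most $R$. It first damps the map, with $\gamma=\eta/(2dR)$. Put

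$$\sigma=\frac{\gamma\eta}{4d},\qquad\rho_0=\frac{\gamma\sigma}8,$$

and choose $\xi$ satisfying (1) for $\beta=\rho_0/(8d)$. Every recursive call asks for a $\xi$-solution.

Solve maintains a box $B=[\ell,h]$ and a contraction $f$ of $B$ into itself, with fixed point $x^*$. It repeats two operations, clipping $f$ to the new box after each.

- If a side has positive length below $\sigma$, it collapses that side to a point and discards the coordinate.
- Otherwise it performs a *cut*: it shrinks one side to at most $\frac78$ of its length while keeping $x^*$ in the box.

A cut does not change $x^*$, and a collapse moves it by at most $\sigma/\gamma$. The final point is therefore within $\eta/4$ of the fixed point of the damped map, as Section 2.2 requires.

It remains to describe a cut. From now on, $d$ is the current dimension and $R_j=h_j-\ell_j\ge\sigma$.

If $d<20$, fix one coordinate $j$ at its midpoint and solve the others recursively, obtaining $y$. If $g_j(y)\ge0$, then $N(y)\le d\xi\le\rho_0$. Observation 1(v) gives $x^*_j\ge y_j-\sigma/8$, which is a cut. The other case is symmetric.

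We may thus assume $d\ge20$, and we put $k=\lfloor d/20\rfloor$. Every recursive call below fixes at least $k$ coordinates. A cut is found by a sequence of *phases*, each made of *steps*, which are built from *pulls*.

#### 4.1.2 Pulls

Let $x\le u$ be points of $B$, and let $\rho\ge\max\{P(x),\rho_0\}$. Put $F=4d\rho$. A pull applies an upward force to coordinate $i$ and records which coordinates it drags along.

**Pull$(i)$.** Start with $y=x$ and $S=\{i\}$, and repeat:

1. Replace $y$ by a $\xi$-solution of $g-3\rho\mathbf 1+F\mathbf e_i$. Each $j\in S$ ranges over $[y_j,u_j]$, and the other coordinates are fixed.
2. If no $j\notin S$ has $g_j(y)>3\rho$, stop and call $i$ *light*.
3. Add one such $j$ to $S$. If now $|S|=d-k+1$, stop and call $i$ *heavy*.

Let $y^i$ and $S_i$ be the final values.

#### 4.1.3 Steps

A step takes $x,u,\rho$ as above and a set $I$ of at least $k$ coordinates. Put $\beta=\rho/(8d)$.

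**Step$(x,u,\rho,I)$.** Run Pull$(i)$ for every $i\in I$. Put $c_i=y^i_i$ for $i\in I$ and $c_j=u_j$ for $j\notin I$. Use Lemma 5 to compute a $\beta$-solution $x'$ of

$$\bar g=g-2\beta\mathbf 1$$

on $[x,c]$, with $\Omega=2\rho$ and $\Phi=5d^2\rho$. A probe at $\tau$ is computed as follows.

1. For each $i\in I$ with $c_i>x_i$, compute a $\xi$-solution $y^{i,\tau}$ of $g-3\rho\mathbf 1$. Coordinate $i$ is fixed at $\tau_i$, and each other $j$ ranges over $[x_j,y^i_j]$.
2. Let $y'$ be the coordinatewise maximum of $x$ and these points.
3. Compute a $\xi$-solution $y$ of $\bar g$. The coordinates of $I$ are fixed at $y'$, and each other $j$ ranges over $[y'_j,u_j]$.
4. Return $v_i=\bar g_i(y)$ for $i\in I$.

Lemma 7 will show that a step has one of three outcomes:

- **(O1)** $P(x')\le\rho/2$.
- **(O2)** Some $j$ has $x'_j=u_j$ and $g_j(x')>0$.
- **(O3)** It provides $i\in I$ and a set $D$ of $d-k$ coordinates such that $x^*_i\ge x'_i$ implies $x^*_j\ge x_j+\rho$ for all $j\in D$.

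#### 4.1.4 Phases

Start with $x$ at the center of $B$. Put $p_j=(x_j-\ell_j)/R_j$, and let $\bar p$ be the average of the $p_j$. Define

$$\mathrm{Hi}=\{j:p_j\ge\tfrac14\},\qquad \mathrm{Lo}=\{j:p_j\le\tfrac34\}.$$

While $P(x)>\rho_0$ and $N(x)>\rho_0$, run an upward phase if $\bar p\le\frac12$ and a downward phase otherwise. A downward phase is the reflection of an upward one.

**Upward phase.** Put $x^0=x$, $\rho=P(x)$, $u_j=\min\{h_j,x_j+R_j/100\}$ and $s=\lceil d/2\rceil$. The sets Hi and Lo refer to $x^0$.

1. For $t=1,\dots,s+1$, let $x^t$ be the result of Step$(x^{t-1},u,\rho,I_t)$. For $t\le s$, the set $I_t$ consists of all coordinates other than $i_1,\dots,i_{t-1}$. For the last step, $I_{s+1}=\mathrm{Lo}$.
2. As soon as a step has outcome (O1) or (O2), end the phase with $x=x^t$. Otherwise let $i_t$ and $D_t$ be given by (O3).
3. If all steps have outcome (O3), make a cut using Lemma 8.

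A phase changes $\bar p$ by at most $\frac1{100}$. Hence $|\bar p-\frac12|\le\frac1{100}$ throughout, and Hi and Lo each contain at least $0.3d$ coordinates.

Suppose that the loop ends with $P(x)\le\rho_0$. Observation 1(v) gives $x^*_j\le x_j+\sigma/8$, which is a cut for any $j\in\mathrm{Lo}$. The case $N(x)\le\rho_0$ is symmetric.

### 4.2 Correctness

We use the inequalities $\xi\le\beta$, $\xi+2\beta\le\rho$ and $2d\xi<\gamma\rho$, which follow from (1).

#### 4.2.1 Pulls and probes

**Claim 1.** *The point $y=y^i$ equals $x$ outside $S_i$ and has the following properties.*

*(a) $g_j(y)\ge3\rho-\xi$ for all $j\in S_i\setminus\{i\}$. If $y_i>x_i$, then $g_i(y)\ge3\rho-F-\xi$.*

*(b) If $x^*_i\ge y_i$, then $x^*_j\ge x_j+\rho$ for all $j\in S_i\setminus\{i\}$.*

*(c) If $i$ is light and $y_j<u_j$, then $g_j(y)\le4\rho$. If $i$ is light and $y_i<u_i$, then $g_i(y)\le4\rho-F$.*

*Proof.* The bound for $j\ne i$ in (a) holds when $j$ enters $S$. Both bounds hold after any call in which the coordinate rises. They persist through the other calls by Observation 1(i). Part (c) follows from the last call and the stopping rule.

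For (b), let $w=y\vee x^*$, and consider a coordinate $l$. If $w_l=x^*_l$, then $g_l(w)\ge0$. Otherwise $l\ne i$ and $w_l=y_l$. In that case either $l\in S_i$ and $g_l(w)\ge0$ by (a), or $w_l=x_l$ and $g_l(w)\ge g_l(x)$.

Therefore $N(w)\le N(x)$, and Observation 1(iii) gives $P(w)\le\rho$. For $j\in S_i\setminus\{i\}$, monotonicity of $f$ now gives

$$\rho\ge g_j(w)\ge g_j(y)-(w_j-y_j)\ge2\rho-(w_j-y_j).$$

Hence $w_j\ge y_j+\rho$, which forces $x^*_j\ge x_j+\rho$. ∎

**Lemma 6.** *In a step, $\Omega=2\rho$ satisfies the requirement of Section 3, and the computed vector $v$ is a probe for $\bar g$.*

*Proof.* Let $z$ be a $\beta$-solution of $\bar g$ on $[x,c]$. Coordinates with $z_j>x_j$ have $g_j(z)\ge\beta$, and the others have $g_j(z)\ge g_j(x)$. Thus $N(z)\le N(x)$ and $P(z)\le\rho$. In particular, $\bar g_i(z)<\Omega$.

Now let $y$ be the point computed for the probe at $\tau$. By construction and Observation 1(i):

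- For $i\in I$, we have $y_i\ge\tau_i$. If $y_i>\tau_i$, then $i$ was raised in some $y^{i',\tau}$ with $i'\ne i$. Hence $v_i\ge3\rho-\xi-2\beta\ge\Omega$.
- For $j\notin I$, we have $\bar g_j(y)\le\xi$ if $y_j<u_j$, and $\bar g_j(y)\ge-\xi$ if $y_j>x_j$.

**The bound on $v$.** Let $i\in I$ have $c_i>x_i$, and put $Q=\{i\}\cup\{j:y^i_j>y^{i,\tau}_j\}$. Observation 1(ii) and Claim 1(a) give

$$g_Q(y^{i,\tau})\ge g_Q(y^i)\ge3\rho|Q|-F-d\xi .$$

Every $j\in Q\setminus\{i\}$ has $g_j(y^{i,\tau})\le3\rho+\xi$. Hence $g_i(y^{i,\tau})\ge-F$. It follows that $g_i(y)\ge-F$: use Observation 1(i) if $y_i=\tau_i$, and the first item above otherwise.

Each remaining coordinate either has nonnegative excess at $y$ or has not moved from $x$. Thus $N(y)\le N(x)+dF$, and so $P(y)\le\rho+dF$. These bounds give $|v_i|\le\Phi$.

**The inequalities (2).** Let $z$ and $Q$ be as in Definition 5. Put $X=\{i\in Q:y_i>z_i+2\xi\}$. Each $i\in X$ has $y_i>\tau_i$, so $v_i\ge\Omega\ge\bar g_i(z)$.

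Let $Q'=(Q\setminus X)\cup\{j\notin I:y_j<z_j\}$. Up to $2\xi$, we have $z\ge y$ on $Q'$ and $z\le y$ outside $Q'$. Therefore

$$\bar g_{Q'}(z)\le\bar g_{Q'}(y)+4d\xi.$$

For $j\in Q'\setminus I$, we have $\bar g_j(z)\ge0$ and $\bar g_j(y)\le\xi$. Removing these coordinates and adding those of $X$ gives the first inequality of (2).

Let $Q''=(I\setminus Q)\cup X\cup\{j\notin I:y_j>z_j\}$. In the same way,

$$\bar g_{Q''}(z)\ge\bar g_{Q''}(y)-4d\xi.$$

For $j\in Q''\setminus I$, we have $\bar g_j(z)\le0$ and $\bar g_j(y)\ge-\xi$. Removing these coordinates and those of $X$ gives the second inequality. ∎

#### 4.2.2 Steps and phases

**Lemma 7.** *A step returns $x'\in[x,u]$ with $g_j(x')\ge\beta$ whenever $x'_j>x_j$. It increases neither $P$ nor any $g_j^-$, and it has outcome (O1), (O2) or (O3).*

*Proof.* The first assertions were shown at the start of the proof of Lemma 6. If $g_j(x')\le3\beta$ for all $j$, then (O1) holds.

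Otherwise some $i$ has $g_i(x')>3\beta$, so $x'_i=c_i$. If $c_i=u_i$, then (O2) holds. In the remaining case, $i\in I$ and $x'_i=y^i_i<u_i$.

Suppose that $i$ is light, and put $Q=\{i\}\cup\{j:x'_j>y^i_j\}$. Every coordinate of $Q$ has positive excess at $x'$. But Observation 1(ii) and Claim 1(c) give

$$g_Q(x')\le g_Q(y^i)\le4d\rho-F=0,$$

a contradiction. Thus $i$ is heavy, and Claim 1(b) gives (O3) with $D=S_i\setminus\{i\}$. ∎

**Lemma 8.** *If all steps of a phase have outcome (O3), one further recursive call yields a cut.*

*Proof.* Each $D_t$ omits $k\le d/20$ coordinates, and $|\mathrm{Hi}|\ge0.3d$. Hence some $j\in\mathrm{Hi}$ is omitted by at most $s/6$ of $D_1,\dots,D_s$. Put $i=i_{s+1}\in\mathrm{Lo}$ and

$$C=\{i_t:t\le s,\ j\in D_t\}\cap D_{s+1}.$$

Since $i_1,\dots,i_s$ are distinct, $|C|\ge5d/12-k\ge k$. Fix the coordinates of $C$ at $x^s$, and compute a $\xi$-solution $y$ of $g$ with the other coordinates ranging over $B$.

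Suppose first that $x^*_j\le x^0_j$. For each $i_t\in C$, outcome (O3) of step $t$ forces $x^*_{i_t}<x^t_{i_t}\le x^s_{i_t}$. Thus $x^*\le y$ on $C$. For $Q=C\cup\{l:y_l>x^*_l\}$, Observation 1(ii) gives $g_Q(y)\le0$. Each $l\in Q\setminus C$ has $g_l(y)\ge-\xi$. Therefore

$$g_C(y)\le d\xi.$$

Suppose instead that $x^*_i\ge x^{s+1}_i$. Outcome (O3) of the last step gives $x^*\ge y+\rho$ on $C$. For $Q=C\cup\{l:y_l<x^*_l\}$, Observation 1(ii) gives $g_Q(y)\ge\gamma\rho$. Each $l\in Q\setminus C$ has $g_l(y)\le\xi$. Therefore

$$g_C(y)\ge\gamma\rho-d\xi>d\xi.$$

The value of $g_C(y)$ thus refutes one of the two suppositions. We learn either that $x^*_j>\ell_j+R_j/4$ or that $x^*_i<\ell_i+0.76R_i$. Each is a cut. ∎

**Lemma 9.** *A cut is found within $O(d^2\log(dR/\rho_0))$ phases.*

*Proof.* By Lemma 7 and its reflection, neither $P$ nor $N$ ever increases. Consider $100d+1$ consecutive phases without a cut, starting with values $P_0$ and $N_0$. We show that $P$ or $N$ falls by a factor of $1-1/(16d)$. We may assume that neither is halved, so every phase ends with (O2).

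In an upward phase, (O2) implies $u_j<h_j$, because $f$ maps $B$ into itself. Thus each phase moves some coordinate $j$ by $R_j/100$. If every coordinate moved in only one direction, there could be at most $100d$ such phases. Hence some coordinate $j$ reverses direction.

By symmetry, suppose that $j$ rises in one phase and that its next movement is downward. After it rises, $g_j\ge\beta\ge P_0/(16d)$. After it falls, $g_j<0$. The upward phases in between do not move $j$, so they do not decrease $g_j$. The downward phases must therefore reduce $g_j^+$ by a total of at least $P_0/(16d)$. They increase no $g_l^+$, so they reduce $P$ by at least that amount.

Initially $P,N\le dR$, and the loop stops when either is at most $\rho_0$. The bound follows. ∎

#### 4.2.3 Running time

Let $L$ bound the bit lengths of the box, $\eta$ and $d$. The logarithms of $1/\gamma$, $1/\sigma$, $1/\rho_0$ and $1/\xi$ are all $O(L)$. Solve makes $O(dL)$ cuts, and every step has $\Phi/\beta=40d^3$. By Lemmas 5 and 9, it performs $(dL)^{O(1)}$ operations and recursive calls.

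Each invocation can keep its points on one dyadic grid with $O(L)$ bits. A recursive call computes a $\xi/2$-solution and rounds it to the caller's grid. This leaves boundary coordinates in place and changes the excess by at most $\xi/2$. The constants $\frac78$ and $0.3$ leave room to round the center, the ceilings $u$ and the cut positions.

The dimension falls by a factor of at least $\frac{40}{39}$ in each recursive call until it is below 20, and by at least one afterwards. The recursion depth is therefore $O(\log d)$. The precision grows by a constant factor per level, so it remains $d^{O(1)}L$. The total time is $(dL)^{O(\log d)}$.

Applying Solve to $\hat f$ with $\eta=1/(2d)$, and then Lemma 4, proves Theorem 3(a). ∎

## 5 Stable matchings from fixed points

A monotone map on an integer box is nonexpansive if raising one input by one raises the sum of its outputs by at most one. We use this test throughout.

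### 5.1 Substitutable choice functions

*Proof of Theorem 1.* Let $C_{\mathcal A}$ and $C_{\mathcal B}$ combine the choice functions of each side. For either side, put $\operatorname{rej}(x)=x-C(x)$. For $y\le x$, substitutability gives

$$\operatorname{rej}(y)\le(y-C(x))^+\le\operatorname{rej}(x).$$

Thus rej is monotone, and size-monotonicity makes it nonexpansive. Theorem 3(a) therefore applies to the standard map [Fle03, HM05]

$$f(x)=\mu-\operatorname{rej}_{\mathcal B}\bigl(\mu-\operatorname{rej}_{\mathcal A}(x)\bigr).$$

At a fixed point $x$, put $y=\mu-\operatorname{rej}_{\mathcal A}(x)$ and $z=x+y-\mu$. Then $z=C_{\mathcal A}(x)=C_{\mathcal B}(y)$.

Definition 1 implies that $C(w)=C(x)$ whenever $C(x)\le w\le x$. Hence both sides choose all of $z$. If $z_e<\mu_e$, then $x_e+y_e>2z_e$, so $x_e>z_e$ or $y_e>z_e$. The corresponding side rejects an additional unit of $e$. Thus $z$ is stable. ∎

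### 5.2 Ties and lower quotas

*Proof of Theorem 2.* Discard isolated vertices, and put $H=1+\sum_vq^+(v)$. Give every unit $e$ a *contract* at each level $\pm1,\dots,\pm H$, and three *ordinary* contracts $X(e),Y(e),Z(e)$. A vertex $a\in\mathcal A$ lists the following blocks in order:

1. levels $-H,\dots,-1$;
2. the $X$ and $Y$ contracts by rank, with $X$ before $Y$ within a rank;
3. the $Z$ contracts;
4. $q^+(a)-q^-(a)$ dummy entries;
5. levels $1,\dots,H$;
6. $q^-(a)$ dummy entries.

The lists in $\mathcal B$ are obtained by exchanging $X$ with $Z$ and changing the sign of every level. Remaining ties are broken by rank, then edge, then unit index. We encode list positions by integer keys of polynomial length, allowing unused keys.

A *cutoff* at $v$ selects a prefix $W_v$ of its list. A unit is matched if one of its contracts lies in both endpoint prefixes. The matched units of each edge form an initial segment, whose length can be found by binary search. The *load* of $v$ counts its matched units and the dummies in $W_v$.

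Let $x_a$ be the cutoff of $a\in\mathcal A$, and let $x_b$ be the negative of the cutoff of $b\in\mathcal B$. Define

$$f_a(x)=x_a+q^+(a)-\operatorname{load}(a),\qquad f_b(x)=x_b+\operatorname{load}(b)-q^+(b).$$

Raising one coordinate by one either leaves $f$ unchanged or raises exactly one output by one. An empty prefix has load zero, and a full prefix has load at least $q^+$. Thus $f$ is monotone, is nonexpansive, and maps its box into itself.

Theorem 3(a), with $d=n$, gives cutoffs at which every load equals $q^+$. Let $M$ be the resulting matching, and fix a common contract for each of its units. The dummies ensure the following.

- An under-subscribed vertex has all of blocks 1–3 in its prefix.
- A deficient vertex has all contracts in its prefix.
- A vertex whose prefix meets block 5 is not surplus.

**Relaxed stability.** Suppose that a blocking unit $e=(a,b)$ is not justified at $a$. If $a$ is under-subscribed, then $Y(e)\in W_a$. Otherwise $a$ holds a strictly worse unit whose other endpoint is surplus. The contract of that unit is not at a negative level, so it comes after $Y(e)$ in the list of $a$. Again $Y(e)\in W_a$.

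If $e$ were also not justified at $b$, then $Y(e)\in W_b$ by symmetry. This would put $e$ in $M$, a contradiction.

**Criticality.** Choose a level $t\in\{1,\dots,H\}$ used by none of the fixed contracts. Let $S\subseteq\mathcal A$ consist of the vertices whose prefixes contain all their level-$t$ contracts. This set contains every deficient vertex of $\mathcal A$ and no surplus vertex.

Let $T\subseteq\mathcal B$ consist of the vertices whose prefixes omit a level-$t$ contract. These vertices are fully subscribed. Their units have contracts above level $t$, and so come from $S$. Moreover, every unit between $S$ and $\mathcal B\setminus T$ is in $M$.

Hence no matching has more units at $S$ than $M$ does. The deficiency of $M$ on $\mathcal A$ equals $\sum_{a\in S}(q^-(a)-|M(a)|)$, so it is minimum. By symmetry, its deficiency on $\mathcal B$ is minimum too.

**Size.** Let $M'$ be relaxed-stable. At each vertex, pair as many units of $M\setminus M'$ as possible with units of $M'\setminus M$. This decomposes the symmetric difference into alternating trails. A trail with an extra $M'$-unit has both ends at vertices with $|M(v)|<|M'(v)|$, which are under-subscribed in $M$.

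Such a trail cannot have length one, since the $Y$ contract of its unit would lie in both prefixes. Suppose that it has length three, with units

$$e_1=(\tilde a,b),\qquad e=(a,b)\in M\setminus M',\qquad e_2=(a,\tilde b).$$

Then $Z(e_1)\notin W_b$ and $X(e_2)\notin W_a$. The contract of $e$ precedes both of these in the respective lists. It must therefore be $Y(e)$, with $b$ strictly preferring $e$ to $e_1$ and $a$ strictly preferring $e$ to $e_2$.

If $\tilde a$ were deficient in $M$, the level-$1$ contract of $e_1$ would lie in both prefixes. Thus $|M'(\tilde a)|>|M(\tilde a)|\ge q^-(\tilde a)$. The same argument applies to $\tilde b$. Both vertices are surplus in $M'$, so $e$ blocks $M'$ without justification, a contradiction.

Every trail with an extra $M'$-unit therefore has length at least five. Summing over the trails and the common units gives $|M'|\le\frac32|M|$. ∎

### 5.3 Salaries and ARRIVAL

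In the job market of [KC82, HM05], each firm–worker pair may sign at most one contract, at a salary in $\{1,\dots,U\}$. Firms prefer lower salaries and workers prefer higher ones. Utilities need not be quasilinear. Choices among contracts are substitutable and size-monotone, and an oracle returns an agent's choice at given salaries.

**Corollary 10.** *A stable outcome of this market can be computed in time polynomial in $m$ and $\log U$.*

*Proof.* Let $D(x)\in\{0,1\}^E$ indicate the firms' choices when salaries of at least $x_e\in\{1,\dots,U+1\}$ are available. Let $S(y)\in\{0,1\}^E$ indicate the workers' choices when salaries of at most $y_e\in\{0,\dots,U\}$ are available.

The maps $x\mapsto x+D(x)$ and $y\mapsto y-S(y)$ are monotone and nonexpansive. Put $y=x-\mathbf 1+D(x)$ and $f(x)=y+\mathbf 1-S(y)$. Theorem 3(b) applies with $\Delta=1$.

At a fixed point, $D(x)=S(y)$, and $x_e=y_e$ on every chosen pair. Both sides therefore choose the same contracts. Every contract is available to at least one side, so the outcome is stable. ∎

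In ARRIVAL [DGK+17], a train starts at a vertex $o$ of a directed graph. Each of the $n$ nonterminal vertices sends it alternately along its first and second outgoing arcs. In the standard form, there are two terminals and every vertex can reach one of them [GHH21]. The task is to decide where the train stops.

**Corollary 11.** *ARRIVAL can be decided in time $n^{O(\log n)}$.*

*Proof.* Given integers $x_v$, send $\lceil x_v/2\rceil$ units along the first arc of $v$ and $\lfloor x_v/2\rfloor$ along the second. Let $f_v(x)$ be the inflow at $v$, plus one if $v=o$, capped at $2^{n+1}$. This map is monotone and nonexpansive, so Theorem 3(a) finds a fixed point $x$.

By conservation, the terminals receive at most one unit in total. By induction along its journey, the train visits each $v$ at most $x_v$ times and uses each arc at most as often as this flow does. Its terminal is therefore the unique one with positive inflow. ∎

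## 6 Conclusion

Stable allocations for substitutable, size-monotone preferences can be computed in quasi-polynomial time when quantities are written in binary. The same holds for critical relaxed-stable matchings with ties and two-sided lower quotas, without losing the $\frac23$ guarantee. With unit quantities and exponentially many salary levels, polynomial time suffices.

Two limitations remain. Our general bound is not polynomial, because recursive calls reduce the dimension only by a constant factor. A polynomial bound in Theorem 3(a) would place ARRIVAL in P. Also, the outcome we compute need not be optimal for either side, whereas deferred acceptance finds such an outcome. We leave both questions open.
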